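\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{amsthm}
\newcommand{\e}{\mathsf{E}}
\newcommand{\p}{\mathsf{P}}
\newcommand{\di}{\mathsf{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}

\newtheorem*{cond1}{Condition}
\newtheorem{thm1}{Theorem}
\newtheorem{cor1}{Corollary}
\newtheorem{lm1}{Lemma}

\title{Strong Gaussian approximation for tree-indexed random walks and discrete snakes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A random walk indexed by a rooted tree is obtained by attaching i.i.d. displacements to the edges and adding them along ancestral lines. On a critical Galton--Watson tree this is the critical branching random walk, and its positions read in depth-first order form the head of the discrete snake. The scaling limit is Le Gall's Brownian snake \cite{LeGall}, whose occupation measure gives Aldous' integrated super-Brownian excursion \cite{Aldous}. This limit theorem is at the basis of the metric theory of random planar maps \cite{CS}. Weak convergence is known in great generality \cite{JM,ADGM,DR}, but much less is known about how closely the discrete and Gaussian objects can be coupled.

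For ordinary partial sums $S_k$ of centered i.i.d. variables with an exponential moment, Koml\'os, Major and Tusn\'ady \cite{KMT} constructed a Gaussian random walk $G_k$ such that
\begin{equation}\label{kmt}
\p\left(\max_{k\leq n}|S_k-G_k|\geq c\log n+x\right)\leq ae^{-bx},\qquad x\geq0.
\end{equation}
Zaitsev \cite{Zait} proved the same for random vectors. The order $\log n$ cannot be improved unless the summands are Gaussian \cite{Bartfai,ER}.

On trees, a strong coupling was constructed by Berestycki, Hutchcroft and Jego \cite{BHJ} in order to transfer results on thick points from branching Brownian motion to branching random walk. Duquesne and Rebei \cite[Section 4.2]{DR} recently gave one under general moment assumptions. The method is to cut the tree into paths and to couple each path separately. The errors then add up along an ancestral line, and the bound is multiplied by the number of paths that a line can meet. At best this is the Horton--Strahler number, which has order $\log n$ for a critical Galton--Watson tree of size $n$ \cite{BDR}. Under exponential moments the resulting rate is $\log^2n$. As far as we know, it has remained open whether the second logarithm is necessary.

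A second difficulty appears if the approximating process is to be the Brownian snake itself. Inequality \eqref{kmt} applies to the {\L}ukasiewicz path of the tree, whereas the variance of a position is given by the height. After normalization these two clocks differ by about $n^{1/4}$ \cite{MM}, so running one Wiener process with both of them produces a spatial error of about $n^{1/8}$.

In this paper we prove that \eqref{kmt} holds on every finite tree, in every dimension, with constants that do not depend on the tree. The starting point is the way in which Bashtova and Shashkin \cite{BS}, using Lemma 2.4 of Merlev\`ede and Rio \cite{MerRio}, removed the loss $n^{1/4}$ for cumulative processes. One places the same Gaussian coefficients on the ordinary Haar basis and on the Haar basis adapted to a random clock. This replaces the random clock by a deterministic one at logarithmic cost, and the new Gaussian process is independent of the clock. We extend this device to trees (Lemma \ref{Clock}) and use it in three ways. It splits an independent Gaussian summand off the displacements. Applied at every instant of a stationary diffusion, it handles their unbounded part. Finally, it exchanges the height for the {\L}ukasiewicz path.

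The last use leads to two corollaries. The first couples the discrete snake of a Galton--Watson forest with the Brownian snake within $O(\log^{3/2}n)$. The second concerns the range of a branching random walk conditioned on its size. We know of no earlier polylogarithmic bounds for these problems. Unlike the rate in the theorem, the powers of the logarithm in the corollaries are not claimed to be optimal.

Several other ideas are borrowed. Heavy paths with weighted subdivisions were used by Sleator and Tarjan \cite{ST} to remove a second logarithm in a data structure, and our subdivision is a variant of the Gilbert--Moore code \cite{GM}. Coupling through a Stein kernel, and recursive coupling of samples drawn without replacement, come from Chatterjee \cite{Chat}, see also \cite{BG}. Lemma \ref{OneStep} follows the method of Bonis \cite{Bonis} and Fang and Koike \cite{FK}, written with a stochastic integral in the spirit of \cite{EMZ}.

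We consider displacements distributed as a random vector $\xi$ in $\R^d$, subject to the following requirement.

\begin{cond1}[{\textbf{A}}]
$\e\xi=0$ and $\e\exp\{s|\xi|\}<\infty$ for some $s>0$.
\end{cond1}

Our notation is as follows.
\begin{itemize}
\item $|\cdot|$ is the Euclidean norm of a vector or a matrix, or the cardinality of a set; $\sigma^2=\di(\xi)$, and $\sigma$ is the square root of this matrix.
\item $T$ is a finite rooted tree with edge set $E$, and $u\wedge v$ is the last common ancestor of vertices $u,v$.
\item A \emph{segment} is a non-empty set of consecutive edges of an ancestral line.
\item For an array $x=(x_e)_{e\in E}$ we put $x(J)=\sum_{e\in J}x_e$, and $x[v]$ is the sum of $x_e$ over the edges between the root and $v$.
\end{itemize}

The second condition concerns an offspring distribution $\pi$ on $\mathbb{Z}_+$ and is needed only in the corollaries.

\begin{cond1}[{\textbf{B}}]
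$\pi$ has mean $1$, variance $\varkappa^2>0$ and a finite exponential moment.
\end{cond1}

\section{Main result}

\begin{thm1}\label{Main}
Assume {\bf(A)}. There are $a,b,c>0$, depending only on the law of $\xi$, with the following property. For every rooted tree with $n\geq1$ edges one can construct on one probability space independent copies $(\xi_e)_{e\in E}$ of $\xi$ and independent $N(0,\sigma^2)$ vectors $(\eta_e)_{e\in E}$ such that for all $x\geq0$
\begin{equation}\label{main}
\p\left(\max_{v\in T}\bigl|\xi[v]-\eta[v]\bigr|\geq c\log n+x\right)\leq ae^{-bx}.
\end{equation}
\end{thm1}

For non-Gaussian $\xi$ the order $\log n$ is optimal for every sequence of trees of height at least $n^{\eps}$, since the lower bound of \cite{Bartfai,ER} applies to the longest line. In particular, it is optimal for critical Galton--Watson trees with finite variance.

\begin{proof}
Below $C$ and $\lambda$ denote large and small positive constants. They may change from line to line and never depend on the tree.

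For random vectors $X,Y$ we write $X\approx Y$ if there are $C,\lambda$ such that, on every tree, an array $(X_e)$ of independent copies of $X$ can be coupled with an array $(Y_e)$ of independent copies of $Y$ so that
\begin{equation}\label{rel}
\max_v\e\exp\{\lambda|X[v]-Y[v]|\}\leq(n+1)^C.
\end{equation}
This is a symmetric relation between laws. It is transitive, by gluing couplings and applying the Cauchy--Schwarz inequality. It is preserved by linear maps and by adding the same independent vector to both sides. It is also preserved by mixing: $\nu\approx\nu'$ implies $p\nu+(1-p)\nu_0\approx p\nu'+(1-p)\nu_0$. To see this, first choose the edges which use $\nu_0$, give them equal values in the two arrays, and contract them.

By Markov's inequality and the union bound, it suffices to prove that $\xi\approx N(0,\sigma^2)$. Passing to a subspace, we assume that $\sigma^2$ is non-degenerate.

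We begin by decomposing the tree. Let $n_e$ be the number of edges descending from $e$, including $e$. Continue each edge which has child edges by one of them with the largest $n_e$. This partitions $E$ into segments ending at leaves, called \emph{heavy paths}. On a heavy path $P=(e_1,\ldots,e_m)$ put
$$w_{e_i}=\frac{n_{e_i}-n_{e_{i+1}}}{n_{e_1}},\qquad z_{e_i}=w_{e_1}+\ldots+w_{e_{i-1}}+\frac{w_{e_i}}2,$$
where $n_{e_{m+1}}=0$. The weights $w_e$ are positive and add up to $1$ on $P$.

We divide $P$ recursively into \emph{blocks}, $P$ being the block of depth $0$. A block $I$ with $|I|\geq2$ is cut into two segments $I'$ and $I''$, the first being nearer to the root. At even depth, $I'$ consists of the edges with $z_e\leq(\min_Iz+\max_Iz)/2$. At odd depth, $|I'|=\lfloor|I|/2\rfloor$.

The ancestral line of a vertex $v$ consists of initial parts of heavy paths $P_1,\ldots,P_q$. Let $f_i$ be the last edge of the $i$-th part. The blocks containing $f_i$ form a \emph{chain} $P_i=I_0\supset I_1\supset\ldots\supset I_D=\{f_i\}$, and the segments $J_j=I_j\setminus I_{j+1}$, $0\leq j\leq D$, partition $P_i$ (here $I_{D+1}=\emptyset$). Denote by $\mathcal J(v)$ the family of all these segments for the $q$ chains of $v$. Its members are pairwise disjoint.

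\begin{lm1}\label{Decomp}
One has $q\leq|\mathcal J(v)|\leq C\log(n+1)$, and $|I_{j+2}|\leq\frac23|I_j|$ in every chain.
\end{lm1}

\begin{proof}
The last claim holds because one of two successive cuts is made at odd depth. A block of depth $2k$ satisfies $\max_Iz-\min_Iz\leq2^{-k}$, while this difference is at least $w_e/2$ if the block contains $e$ and another edge. Hence the chain of $f_i$ has at most $2\log_2(1/w_{f_i})+5$ members. Let $m_i$ be the value of $n_e$ at the first edge of $P_i$, and let $m_{q+1}=1$. Then $m_{i+1}\leq m_i/2$ for $i<q$, so $q\leq1+\log_2n$. Moreover $w_{f_i}\geq m_{i+1}/m_i$, so $\sum_i\log_2(1/w_{f_i})\leq\log_2n$.
\end{proof}

Two facts about chains will be used repeatedly. First, by the geometric decay of $|I_j|$ and Young's convolution inequality, for any real $y_l$
\begin{equation}\label{hardy}
\sum_j\Bigl(\sum_{l\geq j}\sqrt{|I_l|/|I_j|}\;y_l\Bigr)^2\leq C\sum_ly_l^2.
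\end{equation}
Second, let $x$ be an array, let numbers $p_I\in[0,1]$ be attached to the blocks, and put $r_I=x(I')-p_Ix(I)$. Then the sum of $x$ over the part of $P_i$ ending at $f_i$ equals
\begin{equation}\label{interp}
c\,x(I_0)+\sum_{j<D}c_jr_{I_j},
\end{equation}
where $c,c_j\in[0,1]$ do not depend on $x$. This follows by induction from $I_D$ up to $I_0$, using the identities
$$c\,x(I')=cp_Ix(I)+c\,r_I,\qquad x(I')+c\,x(I'')=\bigl(p_I+c(1-p_I)\bigr)x(I)+(1-c)r_I.$$

The next lemma is the tree version of the change of clock in \cite{BS,MerRio}. For $a\in[0,\infty)^E$ write $\delta_a(J)=\bigl|\sqrt{a(J)}-\sqrt{|J|}\bigr|$.

\begin{lm1}\label{Clock}
There is an orthogonal matrix $U(a)$, Borel in $a\in[0,\infty)^E$, with the following property. If $g$ is a standard Gaussian vector in $\R^E$, $X_e=\sqrt{a_e}\,g_e$ and $Y=U(a)g$, then for every vertex $v$
$$Q_v(a):=\di\bigl(X[v]-Y[v]\bigr)\leq C\sum_{J\in\mathcal J(v)}\delta_a(J)^2.$$
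\end{lm1}

\begin{proof}
For a block $I$, let $u_I^a$ be the unit vector with coordinates $\sqrt{a_e/a(I)}$ on $I$ and zero elsewhere. The superscript $1$ refers to $a\equiv1$, and we put $u^a_I=u_I^1$ if $a(I)=0$. For $|I|\geq2$ define $\varphi=\varphi_I^a\in[0,\pi/2]$ and $h_I^a$ by
$$u_I^a=\cos\varphi\;u^a_{I'}+\sin\varphi\;u^a_{I''},\qquad h_I^a=\sin\varphi\;u^a_{I'}-\cos\varphi\;u^a_{I''}.$$
The vectors $h_I^a$, together with the vectors $u_P^a$ of the heavy paths, form an orthonormal basis of $\R^E$. Let $U(a)$ map it onto the corresponding basis for $a\equiv1$.

With $N_I=\langle h_I^a,g\rangle=\langle h_I^1,Y\rangle$, $p_I^a=\cos^2\varphi$ and $s_I^a=\sqrt{a(I)}\cos\varphi\sin\varphi$ we have
\begin{equation}\label{haar}
X(I')=p_I^aX(I)+s_I^aN_I,\qquad Y(I')=p_I^1Y(I)+s_I^1N_I.
\end{equation}
Different heavy paths contribute independently to $X[v]-Y[v]$. So we fix one chain, write $\delta=\delta_a$ and $H=\sum_j\delta(J_j)^2$, and show that its contribution has variance at most $CH$. We apply \eqref{interp} to $x=X-Y$ and $p_I=p_I^a$, for which
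$$r_I=(s_I^a-s_I^1)N_I+(p_I^a-p_I^1)Y(I).$$

Let $\alpha=(\sqrt{a(I')},\sqrt{a(I'')})$ and $\beta=(\sqrt{|I'|},\sqrt{|I''|})$. The function $s_I^a=\alpha_1\alpha_2/|\alpha|$ is $1$-Lipschitz in $\alpha$ and does not exceed $\min\{\alpha_1,\alpha_2\}$. Also
$$|p_I^a-p_I^1|\sqrt{|I|}\leq|\beta|\,|\sin(\varphi_I^a-\varphi_I^1)|\leq\min\{|\beta|,|\alpha-\beta|\}.$$
Therefore, for $I=I_j$, both $|s_I^a-s_I^1|$ and $|p_I^a-p_I^1|\sqrt{|I|}$ are at most
$$\delta(J_j)+t_j,\qquad t_j:=\min\bigl\{\sqrt{|I_j|},\delta(I_{j+1})\bigr\}.$$

We claim that $\sum_jt_j^2\leq CH$. The triangle inequality in $\ell^2$ gives $\delta(I_j)^2\leq H$. Moreover,
\begin{equation}\label{delta}
\delta(I_j)\leq\frac{\bigl|a(I_j)-|I_j|\bigr|}{\sqrt{|I_j|}}\leq2\sum_{l\geq j}\sqrt{|I_l|/|I_j|}\;\delta(J_l)+\frac H{\sqrt{|I_j|}}.
\end{equation}
The indices with $|I_j|\leq H$ contribute at most $CH$, by geometric decay. Those with $|I_{j+1}|>H$ contribute at most $CH$, by \eqref{delta}, \eqref{hardy} and geometric decay. At most one index remains, and it contributes at most $H$. This proves the claim.

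Now $x(I_0)$ has variance $\delta(I_0)^2\leq H$, the variables $N_{I_j}$ are orthonormal, and the standard normal variables $Y(I_j)/\sqrt{|I_j|}$ have the geometrically decaying correlations $\sqrt{|I_l|/|I_j|}$, $l\geq j$. Hence \eqref{interp} has variance at most $CH$.
\end{proof}

\begin{lm1}\label{RandomClock}
Let $A\geq0$ have an exponential moment and $\e A>0$. If $a_e$ are independent copies of $A/\e A$, then
\begin{equation}\label{Q}
\max_v\e\exp\{\lambda Q_v(a)\}\leq(n+1)^C.
\end{equation}
If $M$ is any random vector, $N$ is a standard normal variable independent of $(M,A)$ and $\theta\in\R^d$, then
$$M+\sqrt A\,N\theta\approx M+\sqrt{\e A}\,N\theta.$$
\end{lm1}

\begin{proof}
Since $|a(J)-|J||\geq\max\{\delta_a(J)\sqrt{|J|},\delta_a(J)^2\}$, Bernstein's inequality gives
\begin{equation}\label{bern}
\p(\delta_a(J)>y)\leq2e^{-\lambda y^2},\qquad y\geq0,
\end{equation}
uniformly in $J$. The segments of $\mathcal J(v)$ are disjoint, so \eqref{Q} follows from Lemmas \ref{Decomp} and \ref{Clock}.

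For the second claim take independent copies $(M_e,A_e)$ of $(M,A)$, put $a_e=A_e/\e A$, and let $g$ be independent of them. Conditionally on all $(M_e,A_e)$, the vector $Y=U(a)g$ is standard Gaussian. Hence it is independent of them. The difference $X[v]-Y[v]$ is conditionally $N(0,Q_v(a))$, so \eqref{Q} implies \eqref{rel}.
\end{proof}

We turn to bounded displacements, starting with a single sum. Let $\nu$ be a centered law on the ball of radius $K$, with covariance matrix $\Gamma$. Let $V$ be the sum of a sample of size $k\geq1$ of one of two kinds. Either the sample is i.i.d. with law $\nu$, and then we put $\gamma=k$. Or it is drawn without replacement from a population of size $m>k$ with empirical measure $\nu$, and then we put $\gamma=k(m-k)/m$.

\begin{lm1}\label{OneStep}
Let $z=\sqrt\gamma\,|\Gamma-\Id|$. The sample can be coupled with a standard Gaussian vector $N$ so that
$$\e\exp\{\lambda|V-\sqrt\gamma N|\}\leq3\exp\{C\lambda z^2\},\qquad0<\lambda\leq\lambda_0,$$
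where $C$ and $\lambda_0$ depend only on $K$ and $d$.
\end{lm1}

\begin{proof}
Let $B$ be a standard Wiener process in $\R^d$ independent of the sample, and let $Z_t=tV+B_t$. The conditional law of $V$ given $(Z_u)_{u\leq t}$ depends only on $Z_t$, so the innovation $\widetilde B_t=Z_t-\int_0^t\e(V|Z_u)\,du$ is a standard Wiener process. Define the standard Gaussian vector $N$ by
$$\sqrt\gamma N=\int_0^\infty\frac\gamma{1+\gamma t}\,d\widetilde B_t.$$
Fix $p\geq2$. Computing the differential of $\gamma Z_t/(1+\gamma t)$ on $[0,1/p]$, we get
\begin{equation}\label{three}
V-\sqrt\gamma N=\frac{V-\gamma B_{1/p}}{1+\gamma/p}-\int_{1/p}^\infty\frac{\gamma\,d\widetilde B_t}{1+\gamma t}+\int_0^{1/p}\frac{\gamma\,\e(V-\gamma B_t|Z_t)}{(1+\gamma t)^2}\,dt.
\end{equation}

Let $\nu'$ be the empirical measure of the sample. Let $\nu''$ be that of the rest of the population, or $\nu''=\nu$ in the i.i.d. case. Hoeffding's inequality holds for both kinds of sampling \cite{Hoeff}, and $k,m-k\geq\gamma$. Hence the moments of order at most three of $\nu'$ and $\nu''$ differ from those of $\nu$ by at most $C\sqrt{p/\gamma}$ in $L^p$. In particular $\|V\|_p\leq C\sqrt{\gamma p}$, so the first term on the right of \eqref{three} has $L^p$ norm at most $Cp$. So does the second, whose coordinates are Gaussian with variance at most $p$.

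For the third term put
$$\langle F(D)\rangle=\frac\gamma2\iint F(y''-y')\,\nu'(dy')\,\nu''(dy'').$$
Then $\langle D\rangle=-V/2$. Replacing $\nu'$ and $\nu''$ by $\nu$ turns $\langle DD^T\rangle$ into $\gamma\Gamma$ and, by symmetry, $\langle D^{\otimes3}\rangle$ into zero. Consequently
\begin{equation}\label{moments}
\|\langle DD^T\rangle-\gamma\Gamma\|_p+\|\langle D^{\otimes3}\rangle\|_p\leq C\sqrt{\gamma p}.
\end{equation}
Exchanging a uniformly chosen element of the sample for a draw from $\nu''$ produces an exchangeable pair $(V,V+D)$. Thus $\e\langle D(F(V+D)+F(V))\rangle=0$ for bounded $F$, that is,
$$\e\,VF(V)=\e\langle D(F(V+D)-F(V))\rangle.$$
Taking $F(x)=\e\psi(tx+B_t)$ with bounded $\psi$ and shifting the Gaussian variable, we obtain
$$\e(V|Z_t)=\e\Bigl(\bigl\langle D\bigl(e^{D\cdot B_t-t|D|^2/2}-1\bigr)\bigr\rangle\Big|Z_t\Bigr).$$
For $t\leq1/p$ and $|D|\leq2K$,
$$\Bigl|e^{D\cdot B_t-t|D|^2/2}-1-D\cdot B_t-\tfrac12\bigl((D\cdot B_t)^2-t|D|^2\bigr)\Bigr|\leq C(|B_t|+\sqrt t)^3e^{2K|B_t|},$$
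and the right-hand side has $L^p$ norm at most $C(tp)^{3/2}$. Using \eqref{moments}, the independence of $B$ from the sample and $tp\leq1$, we find
$$\|\e(V-\gamma B_t|Z_t)\|_p\leq C(p+z\sqrt p)\sqrt{\gamma t}+C\gamma(tp)^{3/2}.$$
So the $L^p$ norm of the third term of \eqref{three} is at most
$$C(p+z\sqrt p)\int_0^\infty\frac{\sqrt u\,du}{(1+u)^2}+Cp^{3/2}\int_0^{1/p}\frac{dt}{\sqrt t}\leq C(p+z^2).$$
The vector $N$ does not depend on $p$. Hence $\e|V-\sqrt\gamma N|^p\leq(Cp)^p+(Cz^2)^p$ for all integers $p\geq1$, and it remains to sum the exponential series.
\end{proof}

\begin{lm1}\label{Bounded}
If $X$ is bounded and centered, then $X\approx N(0,\di(X))$.
\end{lm1}

\begin{proof}
We may assume that $\di(X)=\Id$. For each heavy path $P$ draw an i.i.d. sample of size $|P|$, coupled with a Gaussian vector $N_P^\circ$ by Lemma \ref{OneStep}. Then go through the blocks, treating each block before its two parts. Given everything constructed so far, divide the values allotted to $I$ uniformly at random between $I'$ and $I''$. Couple this division with a Gaussian vector $N_I$ by Lemma \ref{OneStep}, applied to the values centered at their average $X(I)/|I|$.

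In the end each sample has been arranged in uniformly random order, so the resulting array $(X_e)$ is i.i.d. Each of the vectors $N_P^\circ,N_I$ is standard Gaussian conditionally on the past. Hence $Y_e=\sum_Pu_P^1(e)N_P^\circ+\sum_Ih_I^1(e)N_I$ are independent standard Gaussian vectors.

Apply \eqref{interp} to $x=X-Y$ and $p_I=|I'|/|I|$. By \eqref{haar}, where $(s_I^1)^2=|I'||I''|/|I|$, each $x(P)$ and each $r_I$ is an error $V-\sqrt\gamma N$ from Lemma \ref{OneStep}. For $x(P)$ we have $z=0$. For $r_I$ the value $z=z_I$ is known before $I$ is divided, and
$$z_I^2\leq C|\widehat X(I)|^2/|I|,\qquad\widehat X_e:=(X_e,\;X_eX_e^T-\Id).$$
Let $\Sigma_1$ be the sum of the norms of these errors over the chains of $v$, and let $\Sigma_2$ be the sum of the corresponding $z_I^2$. Successive conditioning gives
$$\e\exp\{\lambda\Sigma_1-C\lambda\Sigma_2\}\leq3^{|\mathcal J(v)|},\qquad0<\lambda\leq\lambda_0.$$
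By \eqref{hardy}, $\Sigma_2\leq C\sum_{J\in\mathcal J(v)}|\widehat X(J)|^2/|J|$. The terms of this sum are independent. They have a uniformly bounded exponential moment, because the $\widehat X_e$ are i.i.d., bounded and centered. Since $|X[v]-Y[v]|\leq\Sigma_1$, the Cauchy--Schwarz inequality and Lemma \ref{Decomp} give \eqref{rel} for small $\lambda$.
\end{proof}

Unbounded vectors can be treated once a large enough Gaussian summand is added to them.

\begin{lm1}\label{Stein}
Let $M$ be centered with an exponential moment, and let $M'$ have law $N(0,\di(M))$. There is $\ell>0$ such that $M+G\approx M'+G$, where $G$ has law $N(0,2\ell^2\Id)$ and is independent of $M$ and $M'$.
\end{lm1}

\begin{proof}
Let $\Lambda$ be independent of $M$, with density $f(x)=(2\ell)^{-d}e^{-|x|_1/\ell}$, where $|x|_1=\sum_i|x_i|$. Its coordinates are independent and distributed as $\sqrt AN$, with $A$ exponential of mean $2\ell^2$. So $\Lambda\approx G$ by Lemma \ref{RandomClock}, and it suffices to show that $M+\Lambda\approx M'+G$.

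The vector $X=M+\Lambda$ has density $f_*(x)=\e f(x-M)$. Define a diagonal matrix $F(x)$ and a positive semidefinite matrix $R(x)$ by
$$F_{ii}(x)=\frac{\e\,\ell(\ell+|x_i-M_i|)f(x-M)}{f_*(x)},\qquad R(x)=\int_0^1\frac{\e\,MM^Tf(x-uM)}{f_*(x)}\,du.$$
For smooth compactly supported $\psi$ we have
\begin{equation}\label{kernel}
\e\,X\cdot\nabla\psi(X)=\e\,\mathrm{tr}\bigl((F+R)(X)\,\nabla^2\psi(X)\bigr).
\end{equation}
Indeed, the term with $F$ arises from $\Lambda$ through the identity $x_if=-\partial_i(\ell(\ell+|x_i|)f)$. The term with $R$ arises from $\e\,M\cdot\nabla\psi(X)=\e\,M\cdot(\nabla\psi(M+\Lambda)-\nabla\psi(\Lambda))$. Note also that $\e(F+R)(X)=2\ell^2\Id+\di(M)$.

Both $F$ and $R$ are locally Lipschitz. Since $f(x-y)/f(x)$ lies between $e^{-|y|_1/\ell}$ and $e^{|y|_1/\ell}$, for all large $\ell$ we have $|R_{ij}|\leq2K$, with $K$ independent of $\ell$, and $\ell^2\leq F_{ii}(x)\leq C_\ell(1+|x|)$. Let $\eps_i$ be the coordinate vectors and let $\theta_r$ run through $\eps_i$ and $\eps_i\pm\eps_j$, $i<j$. Then
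$$F+R=\sum_rA_r\theta_r\theta_r^T,$$
where $A_r=K+1\pm R_{ij}/2$ for $\theta_r=\eps_i\pm\eps_j$, and $A_r=F_{ii}+R_{ii}-2(d-1)(K+1)$ for $\theta_r=\eps_i$. Fix $\ell$ so large that all $A_r\geq1$. As $A_r(x)\leq C(1+|x|)$, each $A_r(X)$ has an exponential moment. Put $m_r=\e A_r(X)$.

On the edges run independent diffusions
$$dX_e=-X_e\,dt+\sum_r\sqrt{2A_r(X_e)}\,\theta_r\,dB_{r,e}$$
with initial density $f_*$, the $B_{r,e}$ being independent standard Wiener processes. The coefficients are locally Lipschitz with at most linear growth, so the solution exists and is unique. By \eqref{kernel}, the generator applied to any test function has mean zero under $f_*$. Echeverr\'ia's theorem \cite[Theorem 4.9.17]{EK} then provides a stationary solution with this marginal, so $X_e$ is stationary.

Let $a_r(t)=(A_r(X_e(t))/m_r)_{e\in E}$ and $\widetilde B_r(t)=\int_0^tU(a_r(u))\,dB_r(u)$, with $U$ from Lemma \ref{Clock}. By L\'evy's theorem the $\widetilde B_r$ are independent standard Wiener processes in $\R^E$. Let
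$$dY_e=-Y_e\,dt+\sum_r\sqrt{2m_r}\,\theta_r\,d\widetilde B_{r,e},$$
where the $Y_e(0)$ are independent copies of $M'+G$, independent of the rest. Since $\sum_rm_r\theta_r\theta_r^T=\di(M'+G)$, the array $Y(t)$ has the same law for all $t$. At time $t_0=\log(n+1)$,
$$(X-Y)(t_0)[v]=\frac{(X-Y)(0)[v]}{n+1}+\sum_r\sqrt{m_r}\,\theta_rL_r,$$
where $L_r$ is a scalar stochastic integral with quadratic variation
$$[L_r]=\int_0^{t_0}2e^{2(t-t_0)}Q_v(a_r(t))\,dt.$$
The first term has a bounded exponential moment by Jensen's inequality. The same inequality, stationarity and \eqref{Q} give $\e e^{\lambda[L_r]}\leq(n+1)^C$. Finally $\e e^{\pm\lambda L_r}\leq(\e e^{2\lambda^2[L_r]})^{1/2}$, so the arrays $X(t_0)$ and $Y(t_0)$ satisfy \eqref{rel}.
\end{proof}

We can now finish the proof. Choose a ball such that the conditional law of $\xi$ on it has non-degenerate covariance. Then in law $\xi=M+AX$, where $A$ is the indicator that $\xi$ falls in the ball, $X$ has the centered conditional law and is independent of $(M,A)$, and $M$ equals the conditional mean if $A=1$ and equals $\xi$ otherwise. Lemma \ref{Bounded} and the mixing property allow us to replace $X$ by a Gaussian vector. Then $d$ applications of Lemma \ref{RandomClock} give
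$$\xi\approx M+G_0,$$
where $G_0$ is a non-degenerate centered Gaussian vector independent of $M$, and $\di(M)+\di(G_0)=\sigma^2$. The vector $M$ is centered and has an exponential moment.

The summand $G_0$ may be too small for Lemma \ref{Stein}, so we concentrate it on a small fraction of the edges at a time. Take $M'$ and $G$ from that lemma. Choose an integer $k$ so large that $G_0=G'+k^{-1/2}G$ in law, with $G'$ Gaussian. Let $\iota$ be uniform on $\{1,\ldots,k\}$, let $M,M',G,G',\iota$ be independent, and put
$$M_j=M'\mathbf 1\{\iota\leq j\}+M\mathbf 1\{\iota>j\}+G'.$$
For $1\leq j\leq k$,
$$M_{j-1}+k^{-1/2}G\approx M_{j-1}+\mathbf 1\{\iota=j\}G\approx M_j+\mathbf 1\{\iota=j\}G\approx M_j+k^{-1/2}G.$$
The outer relations follow from Lemma \ref{RandomClock}, applied to each coordinate of $G$. The middle one follows from Lemma \ref{Stein} and the mixing property, as the two sides differ only on $\{\iota=j\}$. After $k$ steps we obtain $M+G_0\approx M'+G_0$, and the last vector has law $N(0,\sigma^2)$.
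\end{proof}

The corollaries compare branching random walks with the Brownian snake. For a continuous function $\zeta\geq0$ with $\zeta(0)=0$, let $\check\zeta(u,t)$ be its minimum between $u$ and $t$. The \emph{snake with lifetime $\zeta$} \cite{LeGall} is a centered Gaussian family of paths $\{\omega_t(h),0\leq h\leq\zeta(t)\}$ in $\R^d$ with
$$\e\,\omega_u(h)\omega_t(h')^T=\min\{h,h',\check\zeta(u,t)\}\,\Id.$$
Its \emph{head} is $W(t)=\omega_t(\zeta(t))$. For random $\zeta$ this describes the conditional law given $\zeta$.

\begin{lm1}\label{Snake}
Assume {\bf(A)} and fix $\rho>0$. Let $v_1,\ldots,v_m$, $m\geq2$, list all vertices of a tree, possibly with repetitions. Suppose that non-random $\zeta$, $t_1,\ldots,t_m$, $a\in[0,\infty)^E$ and $\vartheta\geq1$ satisfy
\begin{equation}\label{two}
\delta_a(J)^2\leq\vartheta,\qquad\bigl|\check\zeta(t_i,t_j)-a[v_i\wedge v_j]\bigr|\leq\vartheta
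\end{equation}
for all segments $J$ and all $i,j$. Then $(\xi_e)$ can be coupled with the snake so that
$$\p\Bigl(\max_i|\xi[v_i]-\sigma W(t_i)|\geq C\sqrt\vartheta\log m\Bigr)\leq Cm^{-\rho},$$
where $C$ depends only on $\rho$ and the law of $\xi$.
\end{lm1}

\begin{proof}
Let a heavy path $P$ lead from the vertex $o_P$ to the leaf $l_P$, and let $t_P$ be a time attached to $l_P$. Define a Wiener process $B_P$ on $[a[o_P],a[l_P]]$ as follows. On the interval $(a[o_P]+\vartheta,a[l_P]-\vartheta]$, if it is non-empty, use the increments of $\omega_{t_P}$. Elsewhere use new independent increments.

For $P\neq P'$, the vertex $l_P\wedge l_{P'}$ is equal or ancestral to one of $o_P,o_{P'}$, say to $o_P$. Then $\check\zeta(t_P,t_{P'})\leq a[o_P]+\vartheta$, so the increments borrowed for $B_P$ are uncorrelated with $\omega_{t_{P'}}$. Hence the $B_P$ are independent. Their increments along the edges can be written as $X_e=\sqrt{a_e}\,g_e$, with independent standard Gaussian vectors $g_e$.

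Suppose that the line of $v_i$ meets $q$ heavy paths. By \eqref{two}, for each such path $P$ the sums $X[v_i]$ and $W(t_i)$ share the increment over $(a[o_P]+\vartheta,a[v_i\wedge l_P]-\vartheta]$. What remains of either of them has variance at most $(2q+1)\vartheta$ in each coordinate. Put $Y=U(a)g$, coordinate by coordinate. By Lemmas \ref{Decomp} and \ref{Clock}, the coordinates of $Y[v_i]-W(t_i)$ are centered Gaussian with variance at most $C\vartheta\log m$. It remains to use the union bound and to couple $(\xi_e)$ with $(\sigma Y_e)$ by Theorem \ref{Main}.
\end{proof}

Consider a sequence of independent Galton--Watson trees with offspring law $\pi$, and list their vertices $v_0,v_1,\ldots$ in depth-first order, one tree after another. Attach independent copies of $\xi$ to the edges and place all roots at the origin.

\begin{cor1}\label{Forest}
Assume {\bf(A)} and {\bf(B)}. Let $W$ be the head of the snake with lifetime $\zeta=2R/\varkappa$, where $R$ is a standard reflected Wiener process. For every $\rho>0$ there is $C$ such that for each $n\geq2$ the branching random walk can be coupled with $W$ so that
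$$\p\Bigl(\max_{k\leq n}|\xi[v_k]-\sigma W(k)|\geq C\log^{3/2}n\Bigr)\leq Cn^{-\rho}.$$
\end{cor1}

\begin{proof}
All bounds below hold outside an event of probability $Cn^{-\rho}$. Let $T$ be formed by $v_0,\ldots,v_n$ with the roots identified. Let $\tau_e$ be the number of younger siblings, in the whole forest, of the child at the end of $e$. Put $a_e=2\tau_e/\varkappa^2$.

The descendants of $v_k$ form a Galton--Watson tree. Hence the expected number of segments of length $j$ starting at $v_k$ and carrying prescribed values $\tau_1,\ldots,\tau_j$ is $\prod_{i\leq j}\pi((\tau_i,\infty))$. The numbers $\pi((\tau,\infty))$, $\tau\geq0$, form a probability law with mean $\varkappa^2/2$ and an exponential moment. So \eqref{bern} and summation over $k,j\leq n$ give $\delta_a(J)^2\leq C\log n$ for all segments of $T$. In particular, $\max_ea_e\leq C\log n$.

Let $L$ be the {\L}ukasiewicz path: $L_0=0$, and $L_{k+1}-L_k+1$ is the number of children of $v_k$. It is a centered random walk with step variance $\varkappa^2$, and $\tau[v_k]=L_k-\min_{j\leq k}L_j$, see \cite{LeGallTrees}. Couple $L$ with $\varkappa B$ by \eqref{kmt}, $B$ being a standard Wiener process, and take $R_t=B_t-\min_{u\leq t}B_u$. Then $|\zeta(t)-a[v_{\lfloor t\rfloor}]|\leq C\log n$ for $t\leq n$. Moreover, for $i\leq j\leq n$,
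\begin{equation}\label{lca}
0\leq\min_{i\leq k\leq j}a[v_k]-a[v_i\wedge v_j]\leq\max_ea_e,
\end{equation}
because all these $v_k$ descend from $v_i\wedge v_j$, and one of them is that vertex or its child. Thus \eqref{two} holds with $\vartheta=C\log n$. We apply Lemma \ref{Snake} conditionally on the forest and $\zeta$, using the independent coupling on the exceptional event.
\end{proof}

In general the exponent $3/2$ cannot be replaced by a number below $1$. Indeed, for Laplace displacements the discrete snake makes steps of order $\log n$, while $\p(|W(k+1)-W(k)|>y)\leq C\exp\{-\lambda y^{4/3}\}$. We do not know whether the exponent $1$ can be attained.

For the second corollary, let $T_n$ be the Galton--Watson tree conditioned to have $n$ vertices, for those $n\geq2$ for which this is possible. Let $Z$ be the continuous head of the snake whose lifetime is a normalized Brownian excursion $\mathbf e$. The set $Z([0,1])$ is, up to scaling, the support of the integrated super-Brownian excursion.

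\begin{cor1}\label{Conditioned}
Assume {\bf(A)} and {\bf(B)}. For every $\rho>0$ there is $C$ such that for each $n$ there is a coupling under which, with probability at least $1-Cn^{-\rho}$, the Hausdorff distance between the sets
$$\{\xi[v]:v\in T_n\}\qquad\mbox{and}\qquad(2/\varkappa)^{1/2}n^{1/4}\sigma Z([0,1])$$
is at most $C\log^{5/2}n$. If $\pi$ has finite support, the bound is $C\log^{3/2}n$.
\end{cor1}

\begin{proof}
As before we discard events of probability $Cn^{-\rho}$. The first tree of the forest has $n$ vertices with probability at least $\lambda n^{-3/2}$, and $\rho$ is arbitrary, so estimates for the forest remain valid for $T_n$. Thus $\delta_a(J)^2\leq C\log n$ for all segments, with $a$ as above. Let $y_i+1$, $1\leq i\leq n$, be the offspring numbers. Then $\max|y_i|\leq\Delta$, where $\Delta=C\log n$, or $\Delta=C$ if $\pi$ has finite support. Also $|\sum y_i^2-n\varkappa^2|\leq C\sqrt{n\log n}$, by truncation and Bernstein's inequality.

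Given the unordered collection $\{y_i\}$, take independent uniform times $U_i\in(0,1)$ and put $\Phi(t)=\sum_iy_i\mathbf 1\{U_i<t\}$. By \cite[Part I, Theorem 3]{KMT}, the centered counting function of $m$ uniform points can be coupled with $\sqrt m$ times a Brownian bridge so that their uniform distance exceeds $C\log m+x$ with probability at most $Ce^{-\lambda x}$. Apply this independently for each value taken by the $y_i$, and recall that $\sum y_i=-1$. We obtain a standard bridge $\beta$ with $\sup|\Phi-(\sum y_i^2)^{1/2}\beta|\leq C\Delta^2\log n$. Since $\sup|\beta|\leq C\sqrt{\log n}$,
\begin{equation}\label{bridge}
\sup|\Phi-\varkappa\sqrt n\,\beta|\leq C\Delta^2\log n.
\end{equation}

Regard $(0,1]$ as a circle. Read the $y_i$ in the cyclic order of their times, starting after the jump by which $\Phi$ first reaches its minimum. By the cycle lemma this gives the steps of the {\L}ukasiewicz path of a copy of $T_n$. Let $v_i$ be the vertex corresponding to $y_i$. If $t_*$ minimizes $\beta$, then $\mathbf e(t)=\beta(t_*+t)-\beta(t_*)$ is a normalized excursion \cite{Vervaat}. Put $t_i=U_i-t_*$ modulo $1$.

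For a function $F$ on the circle, let $\mu_F(i,j)$ be the larger of its infima over the two closed arcs with ends $U_i,U_j$, minus $\inf F$ (for $i=j$ one arc is a point). Then $\mu_\beta(i,j)=\check{\mathbf e}(t_i,t_j)$, while $\mu_\Phi(i,j)$ differs by at most $1$ from the minimum of the {\L}ukasiewicz path between $v_i$ and $v_j$. The functional $\mu_F$ is $2$-Lipschitz for the uniform norm. So \eqref{bridge} and \eqref{lca} give \eqref{two} with $\zeta=2\sqrt n\,\mathbf e/\varkappa$ and $\vartheta=C\Delta^2\log n$. By Lemma \ref{Snake},
$$\max_i\bigl|\xi[v_i]-(2/\varkappa)^{1/2}n^{1/4}\sigma Z(t_i)\bigr|\leq C\Delta\log^{3/2}n.$$

The gaps between the $t_i$ are at most $Cn^{-1}\log n$. The conditional variance of each coordinate of $Z(t)-Z(u)$ is distributed as $\mathbf e(|t-u|)$, by the re-rooting invariance of the Brownian tree. Hence $|Z(t)-Z(u)|/|t-u|^{1/4}$ has uniformly exponential tails. Dyadic chaining then bounds the oscillation of $n^{1/4}Z$ on every gap by $C\log^{5/4}n$, which completes the proof.
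\end{proof}

For example, take $\pi$ geometric and $\xi$ uniform on $\{-1,0,1\}$. By the bijection between labelled trees and quadrangulations \cite{CS}, the radius of a uniform quadrangulation with $n$ faces, seen from a uniform vertex, can be coupled with $(8n/9)^{1/4}(\max Z-\min Z)$ within $O(\log^{5/2}n)$.

\end{document}
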